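\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb,enumerate}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{notation}[thm]{Notation}

\newcommand\Bc{{\mathcal B}}
\newcommand\Ec{{\mathcal E}}
\newcommand\Fc{{\mathcal F}}
\newcommand\Gc{{\mathcal G}}
\newcommand\Lc{{\mathcal L}}
\newcommand\Mcal{{\mathcal M}}
\newcommand\Vc{{\mathcal V}}
\newcommand\Xc{{\mathcal X}}
\newcommand\FM{{\mathcal{FM}}}
\newcommand\Cpx{{\mathbf C}}
\newcommand\Rat{{\mathbf Q}}
\newcommand\Ex{{\mathbf E}}
\newcommand\eps{\epsilon}
\newcommand\id{{\operatorname{id}}}
\newcommand\tr{\operatorname{tr}}
\newcommand\Tr{\operatorname{Tr}}
\newcommand\avg{\operatorname*{avg}}
\newcommand\re{\operatorname{Re}}

\begin{document}

\title[The gap between unitary moments]{The exact gap between tracial and matricial unitary moments}
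\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Since Connes' embedding problem has a negative answer, second--order moments of unitaries in tracial algebras cannot always be approximated by those of unitary matrices. We determine by how much the approximation can fail. In the Schur multiplier norm, the distance between the two sets of $n\times n$ moment matrices tends to $2-\pi/2$. The worst ratio between the matricial and tracial maxima of a Hermitian form is $\pi/4$ for positive forms and $1/2$ for forms with zero diagonal. Semidefinite programming approximates the matricial maximum within these ratios, and no algorithm does better. For factorizable quantum channels, the largest distance is $2-128/(9\pi^2)$.
\end{abstract}

\maketitle

\section{Introduction}

Connes' embedding problem asks whether every separable II$_1$--factor embeds in an ultrapower of the hyperfinite II$_1$--factor. Kirchberg~\cite[Proposition~4.6]{Ki93} reduced it to a question about second--order moments of unitaries, and Dykema and Juschenko~\cite{DJ} began the study of the convex sets that these moments form.

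\begin{defi}
Let $\Theta_n$ be the set of positive semidefinite $n\times n$ complex matrices with unit diagonal. Let $\Gc_n$ consist of the matrices $\big(\tau(U_j^*U_k)\big)_{j,k}$, where $U_1,\ldots,U_n$ are unitaries in a C$^*$--algebra with a tracial state $\tau$. Let $\Fc_n$ be the closure of the set of those arising from matrix algebras with the normalized trace $\tr$.
\end{defi}

The sets $\Fc_n\subseteq\Gc_n\subseteq\Theta_n$ are compact and convex, and Connes' problem asks whether $\Fc_n=\Gc_n$ for all $n$. Ji, Natarajan, Vidick, Wright and Yuen~\cite{JNVWY} showed that the answer is no. There are now explicit counterexamples (see \cite{ALT}, \cite{GYZ1}, \cite{WZ}), and one involving the second moments of only eight projections~\cite{GYZ2}. These results separate $\Fc_n$ from $\Gc_n$ for large $n$, but they do not say how far apart the two sets can be. We answer that question, for the following three measures of distance.

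\begin{defi}
Let $\|X\|_S$ be the norm of Schur multiplication by $X$ on $M_n(\Cpx)$. For a Hermitian $A\in M_n(\Cpx)$, let
\[
v_\Fc(A)=\max_{X\in\Fc_n}\sum_{j,k}A_{jk}X_{jk},
\]
and define $v_\Gc(A)$ and $v_\Theta(A)$ likewise. For $X\in\Theta_n$ let, as in~\cite[Section~4]{DJ},
\[
a_X=\sup\{t\in[0,1]\mid tX+(1-t)I\in\Fc_n\}.
\]
\end{defi}

\begin{thm}\label{thm:main}
\begin{enumerate}[(i)]
\item We have
\[
\lim_{n\to\infty}\;\max_{X\in\Gc_n}\;\min_{Y\in\Fc_n}\|X-Y\|_S=2-\frac\pi2\,,
\]
and the same holds with $\Theta_n$ in place of $\Gc_n$.
\item If $A\ge0$, then $v_\Fc(A)\ge\frac\pi4v_\Theta(A)$. For every $\eps>0$ there are $n$ and an orthogonal projection $A\in M_n(\Cpx)$ such that
\[
v_\Gc(A)=v_\Theta(A)=n,\qquad v_\Fc(A)\le\Big(\frac\pi4+\eps\Big)n.
\]
\item If $A$ is Hermitian with zero diagonal, then $v_\Fc(A)\ge\frac12v_\Theta(A)$. For every $\eps>0$ there is such an $A$ with $v_\Gc(A)\ge1$ and $v_\Fc(A)\le\frac12+\eps$. Moreover,
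\[
\inf_n\;\inf_{X\in\Gc_n}a_X=\inf_n\;\inf_{X\in\Theta_n}a_X=\frac12\,.
\]
\end{enumerate}
\end{thm}

Thus, by each of these measures, moments of unitaries in tracial algebras can be as far from $\Fc_n$ as arbitrary correlation matrices can. The same constants mark the boundary between what can be computed in polynomial time and what cannot be computed at all.

\begin{thm}\label{thm:undec}
Let $c>\pi/4$. There is no algorithm that, given a positive semidefinite matrix $A$ with entries in $\Rat(i)$, returns a rational number $\beta$ with
\[
c\beta\le v_\Fc(A)\le\beta.
\]
The same is true for $c>1/2$ and Hermitian matrices with zero diagonal.
\end{thm}

For $c<\pi/4$, respectively $c<1/2$, Theorem~\ref{thm:main} shows that such a $\beta$ is obtained by solving the semidefinite program for $v_\Theta(A)$.

The method applies also to the reformulation of Connes' problem by Haagerup and Musat~\cite{HM}. For a tracial von Neumann algebra $(\Mcal,\tau)$ and a unitary $U\in M_n(\Cpx)\otimes\Mcal$, put
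\[
\Phi_U(b)=(\id\otimes\tau)\big(U^*(b\otimes1)U\big),\qquad b\in M_n(\Cpx).
\]
Let $\FM_n$ be the set of these \emph{factorizable channels}, and let $\FM_n^{\rm mat}$ be the closure of the set of those for which $\Mcal$ is a matrix algebra. Connes' problem asks whether these two sets always agree.

\begin{thm}\label{thm:channels}
We have
\[
\sup_n\;\sup_{\Phi\in\FM_n}\;\inf_{\Psi\in\FM_n^{\rm mat}}\|\Phi-\Psi\|_{cb}=2-\frac{128}{9\pi^2}\,.
\]
\end{thm}

The universal bounds in these theorems come from familiar rounding constructions. The constant $\pi/4$ is that of the complex little Grothendieck inequality (see~\cite{SZY}). The constant $1/2$ comes from the anticommutation relations, as in Haagerup and Itoh~\cite{HI}, and $64/(9\pi^2)$ occurs in the work of Bandeira, Kennedy and Singer~\cite{BKS}. (The bounds $a_X\ge6/(n^2-n)$ of~\cite{DJ} and $a_X\ge1/\lfloor\sqrt n\rfloor$ of~\cite{KLPR} use only commuting unitaries.) Our contribution is that tracial moments attain the universal bounds.

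The closest earlier work concerns NP--hardness. Bri\"et, Regev and Saket~\cite{BRS}, following Guruswami, Raghavendra, Saket and Wu~\cite{GRSW}, obtained optimal hardness ratios for Grothendieck problems. We borrow their plan, which is to project onto a space of consistent linear functions and then apply a central limit theorem. Here, however, the values are matrices of unbounded size, and the obstruction is the absence of any approximate matrix solution. We replace their use of smooth label cover by a monotonicity argument on tensor powers, and we need a sharp inequality for Gaussian matrices. Optimal undecidability results for other noncommutative optimization problems were proposed by Mousavi and Spirig~\cite{MS}, conditionally on a quantum unique games conjecture. Our results use no conjecture, but they do use the theorem of~\cite{JNVWY}.

In Section~\ref{sec:round} we give the rounding constructions, and in Section~\ref{sec:gauss} we prove the Gaussian inequality. Section~\ref{sec:hyper} contains the argument on tensor powers. Theorems~\ref{thm:main} and~\ref{thm:undec} are proved in Section~\ref{sec:gap}, and Theorem~\ref{thm:channels} in Section~\ref{sec:channels}.

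\section{Rounding}\label{sec:round}

We include the short proof of the following proposition for convenience.

\begin{prop}\label{prop:round}
Let $X\in\Theta_n$. Then
\begin{enumerate}[(i)]
\item $\frac12X+\frac12I\in\Fc_n$,
\item $\frac\pi4X+(1-\frac\pi4)Z\in\Fc_n$ for some $Z\in\Theta_n$.
\end{enumerate}
\end{prop}
\begin{proof}
Write $X_{jk}=\langle f_k,f_j\rangle$ with unit vectors $f_j\in\Cpx^n$, and let $c_j$ be the creation operator of $f_j$ on the exterior algebra of $\Cpx^n$. Then $c_j^2=0$ and $c_j^*c_k+c_kc_j^*=X_{jk}1$. For independent random signs $\sigma_j$, the matrices $V_j=c_j+\sigma_jc_j^*$ are unitary, and
\[
\Ex\tr(V_j^*V_k)=\tr(c_j^*c_k)=X_{jk}/2\qquad(j\ne k).
\]
Convexity of $\Fc_n$ gives (i).

For (ii), take jointly Gaussian standard complex random variables with $\Ex\,\overline{g_j}g_k=X_{jk}$, and write
\[
\frac{g_j}{|g_j|}=\frac{\sqrt\pi}2g_j+r_j.
\]
Since $\Ex|g_j|=\sqrt\pi/2$, the remainder $r_j$ is orthogonal to $g_j$. Each $g_k$ is a multiple of $g_j$ plus a centered variable independent of $g_j$, so $r_j$ is orthogonal to $g_k$ as well. The moment matrix of the commuting unitaries $g_j/|g_j|$ is therefore $\frac\pi4X+(\Ex\,\overline{r_j}r_k)_{j,k}$. It belongs to $\Fc_n$ by~\cite[Proposition~2.5]{DJ}.
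\end{proof}

\section{Gaussian matrices}\label{sec:gauss}

In this section we show that matrix coefficients cannot bring a complex Gaussian sum closer to a unitary than scalar coefficients do. The norms $\|\cdot\|_p$ refer to normalized traces, except where stated otherwise. We write $\tau$ for the trace on a tensor product. For classical random variables it includes the expectation.

\begin{prop}\label{prop:gauss}
Let $(g_\alpha)_{\alpha\in J}$ be a finite family of either independent standard complex Gaussian variables or free standard circular elements, and let $g$ denote one of them. Let $a_\alpha\in M_d(\Cpx)$ satisfy $\sum\|a_\alpha\|_2^2\le1$, and put $x=\sum g_\alpha\otimes a_\alpha$. Then
\begin{equation}\label{eq:logdet}
\tau\log(1+s^{-2}x^*x)\le\tau\log(1+s^{-2}g^*g),\qquad(s>0).
\end{equation}
\end{prop}

\begin{proof}[Proof in the Gaussian case]
For an arbitrary family $a=(a_\alpha)$ in $M_d(\Cpx)$, put
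\[
C=\sum a_\alpha^*a_\alpha,\quad R=\sum a_\alpha a_\alpha^*,\quad t=\tr C=\tr R,\quad F(a)=\tau\log(1+x^*x).
\]
Let $\varphi(t)=\int_0^\infty e^{-y}\log(1+ty)\,dy$. As $\varphi$ is increasing, it suffices to prove $F(a)\le\varphi(t)$ for all $a$. Integration by parts gives
\begin{equation}\label{eq:ode}
\varphi(t)=t-t^2\varphi'(t).
\end{equation}

Let $G_u=(u+x^*x)^{-1}$ and $\widetilde G_u=(u+xx^*)^{-1}$ for $u>0$. We have $\partial G_u/\partial g_\alpha=-G_ux^*a_\alpha G_u$ and $1-xG_ux^*=u\widetilde G_u$. Gaussian integration by parts, followed by the Cauchy--Schwarz inequality, gives
\begin{align*}
\tau(x^*xG_u)&=\sum_\alpha\Ex\,\overline{g_\alpha}\tr(a_\alpha^*xG_u)
=u\sum_\alpha\tau(a_\alpha^*\widetilde G_ua_\alpha G_u)\\
&\le\frac u2\,\tau\big(R\widetilde G_u^2+CG_u^2\big).
\end{align*}
Integrating against $du/u$ over $[1,\infty)$, we get
\begin{equation}\label{eq:stein}
F(a)\le\tfrac12\tr\big(R\,\Ex\widetilde G_1+C\,\Ex G_1\big).
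\end{equation}

Fix $\eps>0$. We have $F(a)\le\log(1+t)$ by Jensen's inequality, while $\varphi(t)\ge\log t-O(1)$. Hence $F(a)-(1+\eps)\varphi(t)$ attains a maximum on $M_d(\Cpx)^J$. Suppose it does so at a point with $t>0$, and put $\lambda=(1+\eps)\varphi'(t)$. Varying all the $a_\alpha$ in the directions $a_\alpha h$, and then in the directions $ha_\alpha$, with $h$ Hermitian, gives
\[
1-\Ex G_1=\lambda C,\qquad 1-\Ex\widetilde G_1=\lambda R.
\]
At this point, therefore, \eqref{eq:stein} and~\eqref{eq:ode} yield
\[
F(a)\le t-\frac\lambda2\tr(R^2+C^2)\le t-\lambda t^2\le\varphi(t).
\]
So the maximum is at most zero. Now let $\eps\to0$.
\end{proof}

The free case follows from a variational formula, of a kind known for the mutual information of random channels (see~\cite{HLN}).

\begin{proof}[Proof in the free case]
Put $\Gamma(b)=\sum a_\alpha^*ba_\alpha$ and $\Gamma_*(b)=\sum a_\alpha ba_\alpha^*$. Let $G_u$ and $H_u$ be the images of $(u+x^*x)^{-1}$ and $u(u+xx^*)^{-1}$ under $\tau\otimes\id$. The standard equation for the Cauchy transform of an operator--valued semicircular element (see~\cite{HRS}), applied to $\left(\begin{smallmatrix}0&x\\x^*&0\end{smallmatrix}\right)$, reads
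\[
G_u^{-1}=u+\Gamma(H_u),\qquad H_u^{-1}=1+\Gamma_*(G_u).
\]
This says that $G_u$ is a critical point of the function
\[
f_u(b)=\tr\big(ub-1-\log b+\log(1+\Gamma_*(b))\big)
\]
on positive definite matrices. Thus $f_u(G_u)$ and $\tau\log(u+x^*x)$ both have derivative $\tr G_u$ in $u$. Both are $\log u+o(1)$ as $u\to\infty$, so they are equal.

Every positive definite matrix lies on a curve $b(\lambda)=G_u^{1/2}e^{\lambda h}G_u^{1/2}$ with $h$ Hermitian. Along such a curve, $\tr b$ is convex and $\tr\log b$ is affine. By the Cauchy--Binet formula, $\det(1+\Gamma_*(b(\lambda)))$ is a sum of real exponentials in $\lambda$ with nonnegative coefficients, so its logarithm is convex. Hence $G_u$ minimizes $f_u$. Testing on scalars and using Jensen's inequality, we obtain
\[
\tau\log(u+x^*x)\le\min_{b>0}\big(ub-1-\log b+\log(1+b)\big).
\]
By the case $x=g$ of what we have just proved, the right--hand side is $\tau\log(u+g^*g)$. Take $u=s^2$.
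\end{proof}

We will combine~\eqref{eq:logdet} with the identity
\begin{equation}\label{eq:L1}
\|x\|_1=\frac1\pi\int_0^\infty\tau\log(1+s^{-2}x^*x)\,ds.
\end{equation}
In particular, Proposition~\ref{prop:gauss} gives the sharp bound $\|x\|_1\le\|g\|_1$.

\begin{notation}
For a finite set $J$, we use two kinds of families $(z_\alpha)_{\alpha\in J}$ of unitary matrices.
\begin{itemize}
\item The \emph{commuting family} consists of the coordinate functions on $\{\pm1,\pm i\}^J$, viewed as diagonal matrices. For it we put $\gamma=\sqrt\pi/2$.
\item A \emph{free family of order $K\ge2$} consists of the generators in the regular representation of a finite quotient of the free group on $J$, in which no nontrivial word of length at most $K$ becomes trivial. These exist by residual finiteness. For them we put $\gamma=8/(3\pi)$.
\end{itemize}
Both kinds are orthonormal, and $\gamma=\|g\|_1$ for a Gaussian, respectively circular, element $g$. For a matrix $a$ we write
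\[
\kappa(a)=a^*a(1+a^*a)^{-1}.
\]
\end{notation}

The next lemma is proved by Lindeberg's replacement method.

\begin{lemma}\label{lem:lind}
For every $\eps>0$ there is $\delta>0$ with the following property. Let $(z_\alpha)_{\alpha\in J}$ be the commuting family, or a free family whose order is large enough in terms of $|J|$ and $\eps$. If matrices $a_\alpha\in M_d(\Cpx)$ satisfy
\[
\sum\|a_\alpha\|_2^2\le1,\qquad\sum\|\kappa(a_\alpha)\|_2^2\le\delta,
\]
then $\big\|\sum z_\alpha\otimes a_\alpha\big\|_1\le\gamma+\eps$.
\end{lemma}
\begin{proof}
Let $0<\eta<1$ and write $a_\alpha=a_\alpha'+a_\alpha''$, where $a_\alpha''=a_\alpha1_{(\eta,\infty)}(|a_\alpha|)$. On the support of $|a''_\alpha|$ we have $\kappa(a_\alpha)\ge\eta^2/2$, so these supports have total trace at most $4\delta/\eta^4$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:large}
\Big\|\sum z_\alpha\otimes a''_\alpha\Big\|_1\le2\sqrt\delta/\eta^2.
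\end{equation}
Also $\sum\|a'_\alpha\|_3^3\le\eta$, and $y=\sum z_\alpha\otimes a'_\alpha$ has operator norm at most $|J|$.

In the free case, approximate the square root on $[0,|J|^2]$ by a polynomial. If the order is large enough, then replacing the $z_\alpha$ by free Haar unitaries changes $\|y\|_1$ by at most $\eps/4$, uniformly in the $a_\alpha$. We make this replacement.

Take $g_\alpha$ as in Proposition~\ref{prop:gauss}, independent of, respectively free from, the $z_\alpha$. Write $L_s(x)=\tau\log(1+s^{-2}x^*x)$ and $\hat x=\left(\begin{smallmatrix}0&x\\x^*&0\end{smallmatrix}\right)$. The $j$th derivative of $\lambda\mapsto L_s(x+\lambda h)$ is
\[
2(-1)^{j-1}(j-1)!\,\re\tau\Big(\big((\hat x+\lambda\hat h+is)^{-1}\hat h\big)^j\Big).
\]
So the second--order Taylor expansion of $L_s(x+h)$ has error at most $\frac23s^{-3}\|h\|_3^3$.

Replace the $z_\alpha$ in $y$ by the $g_\alpha$, one at a time. At each step $h$ is $z_\alpha\otimes a'_\alpha$ or $g_\alpha\otimes a'_\alpha$, and $x$ is the sum of the remaining terms. The Taylor terms of orders at most two agree for the two choices of $h$. Indeed, let $w,w'$ be centered, and let $b,b'$ be independent of them or free from them. Then $\tau(bw)=0$, and $\tau(bwb'w')$ equals $\tau(bb')\tau(ww')$ or $\tau(b)\tau(b')\tau(ww')$, respectively. Moreover, $z_\alpha$ and $g_\alpha$ have the same $*$--moments of orders one and two.

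Since $\|g\|_3^3\le\sqrt2$, Proposition~\ref{prop:gauss} now gives
\[
L_s(y)\le L_s(g)+2\eta s^{-3}.
\]
We also have $L_s(y)\le\log(1+s^{-2})$ by Jensen's inequality. Using these two bounds in~\eqref{eq:L1}, for $s\ge\sigma$ and $s<\sigma$ respectively, we get
\[
\|y\|_1\le\gamma+\frac\eta{\pi\sigma^2}+\frac1\pi\int_0^\sigma\log(1+s^{-2})\,ds.
\]
Choose $\sigma$, then $\eta$, then $\delta$, so that the last two terms and the right--hand side of~\eqref{eq:large} are each at most $\eps/4$.
\end{proof}

\section{Hypergraphs and their tensor powers}\label{sec:hyper}

In this section we convert the absence of approximate matrix solutions of a system of equations into the hypothesis of Lemma~\ref{lem:lind}.

\begin{defi}
A \emph{hypergraph} $H$ is a finite set $\Vc$ together with a nonempty family $\Ec$ of subsets, called edges, that cover $\Vc$. A \emph{solution} of $H$ in a tracial von Neumann algebra is a family of projections $(P_v)_{v\in\Vc}$ such that $\sum_{v\in e}P_v=1$ for every $e\in\Ec$. We call $H$ \emph{obstructed} if it has no solution in any tracial ultraproduct of matrix algebras.
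\end{defi}

We use MIP$^*$=RE in the following form.

\begin{thm}[\cite{JNVWY}]\label{thm:MIP}
\begin{enumerate}[(i)]
\item From a Turing machine one can compute a hypergraph that has a solution in a matrix algebra if the machine halts, and is obstructed if it does not.
\item Some obstructed hypergraph has a solution in a tracial von Neumann algebra.
\end{enumerate}
\end{thm}

Here is the translation from the usual formulation. One computes from the machine a synchronous game. If the machine halts, the game has a perfect strategy consisting of partitions of unity $(P_{x,a})_a$ in a matrix algebra, evaluated with the normalized trace. Otherwise every such strategy wins with probability at most $1/2$. A strategy is perfect when $P_{x,a}P_{y,b}=0$ for each losing pair that can occur.

Take the pairs $(x,a)$ as vertices, omitting those that lose against themselves, and take one edge for each question $x$. For each losing pair of distinct vertices, add a new vertex and an edge consisting of these three. Solutions are then the same as perfect tracial strategies. Partitions of unity lift from matrix ultraproducts, so (i) follows.

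The absence of a perfect tracial strategy can be certified by semidefinite programming (\cite{NPA}, \cite{PSSTW}). If (ii) were false, then non--halting could be certified, which is impossible. An explicit example for (ii) is provided by the linear system of~\cite{GYZ1}.

\medskip

In the next two lemmas, $\rho$ is an arbitrary positive multiple of the trace on a matrix algebra, and $\|\cdot\|_2$ is taken with respect to $\rho$. Put $\Lc(b)=\rho(\log(1+b^*b))$. For a family $(b_v)_{v\in e}$ and independent random signs $\sigma_v$, put
\[
\Delta_e=\sum_{v\in e}\Lc(b_v)-\Ex\,\Lc\Big(\sum_{v\in e}\sigma_vb_v\Big).
\]
As in Lamperti's description of isometries~\cite{La}, we show that near equality in an inequality of Clarkson type forces the summands to be nearly disjoint. Replacing each $b_v$ by $\hat b_v$ and halving the trace changes none of $\Lc(b_v)$, $\|b_v\|_2$, $\|\kappa(b_v)\|_2$ and $\Delta_e$. So it is enough to treat Hermitian matrices.

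\begin{lemma}\label{lem:defect}
Let $(b_v)_{v\in e}$ be Hermitian. Then $\Delta_e\ge0$, and for distinct $v,w\in e$,
\begin{equation}\label{eq:orth}
\|\kappa(b_v)\kappa(b_w)\|_2^2\le\rho\big(\kappa(b_v)\kappa(b_w)\big)\le\Delta_e.
\end{equation}
Moreover, with a constant $C$ depending only on $|e|$,
\begin{equation}\label{eq:add}
\Big\|\kappa\Big(\sum_{v\in e}b_v\Big)-\sum_{v\in e}\kappa(b_v)\Big\|_2\le C\sqrt{\Delta_e}.
\end{equation}
\end{lemma}
\begin{proof}
By concavity, $\Ex\,\Lc(\sum\sigma_vb_v)\le\rho(\log(1+\sum b_v^2))$. For $A,B\ge0$, put $A'=A(1+A)^{-1}$ and $B'=B(1+B)^{-1}$. Then
\[
1+A+B=(1+A)(1-A'B')(1+B),
\]
and the eigenvalues of $A'B'$ lie in $[0,1)$. Taking determinants gives
\[
\rho(\log(1+A))+\rho(\log(1+B))-\rho(\log(1+A+B))\ge\rho(A'B')\ge0.
\]
Apply this to $b_v^2$ and $b_w^2$, and then add the remaining squares one at a time. This proves $\Delta_e\ge0$ and the second inequality in~\eqref{eq:orth}. The first holds because $0\le\kappa\le1$.

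For Hermitian $a$, let $r(a)=(1-ia)^{-1}$ and $c(a)=1-r(a)$. These are normal contractions, and $|c(a)|^2=\re c(a)=\kappa(a)$. For Hermitian $a,b$ put $D=c(a)c(b)$, so that
\[
\|D\|_2^2=\|c(b)c(a)\|_2^2=\rho(\kappa(a)\kappa(b)).
\]
We have $1-i(a+b)=(1-ia)(1-D)(1-ib)$, and hence
\[
r(a+b)=r(b)(1-D)^{-1}r(a).
\]
Write $D=D_0+D_1$ with $D_1=D1_{(1/2,1]}(|D|)$. The support of $|D_1|$ has trace at most $4\|D\|_2^2$. The matrix $r(a+b)-r(b)(1-D_0)^{-1}r(a)$ has operator norm at most $3$ and rank at most that of $D_1$, so its $2$--norm is at most $6\|D\|_2$. Also $\|(1-D_0)^{-1}-1\|_2\le2\|D\|_2$. Thus $\|r(a+b)-r(b)r(a)\|_2\le8\|D\|_2$, and so
\[
\|c(a+b)-c(a)-c(b)\|_2\le9\|c(a)c(b)\|_2.
\]
By~\eqref{eq:orth} and induction on the number of summands, $\|c(\sum b_v)-\sum c(b_v)\|_2\le C\sqrt{\Delta_e}$. Taking real parts gives~\eqref{eq:add}.
\end{proof}

\begin{lemma}\label{lem:rigid}
Let $H$ be obstructed and let $\delta>0$. There is $\eta>0$ with the following property. Suppose $(b_v)_{v\in\Vc}$ are matrices such that $b=\sum_{v\in e}b_v$ does not depend on $e\in\Ec$, and
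\[
\avg_{e\in\Ec}\sum_{v\in e}\|b_v\|_2^2\le1,\qquad\avg_{e\in\Ec}\Delta_e\le\eta.
\]
Then $\avg_{e\in\Ec}\sum_{v\in e}\|\kappa(b_v)\|_2^2\le\delta$.
\end{lemma}
\begin{proof}
Suppose not, and take a sequence of Hermitian counterexamples with $\eta\to0$. We suppress the index of the sequence and take limits along a free ultrafilter. Put $y_v=\kappa(b_v)$ and $y=\kappa(b)$. These are positive contractions with bounded traces, and $\rho(y)\le\|b\|_2^2\le|\Vc|$. By Lemma~\ref{lem:defect}, for every edge $e$ and distinct $v,w\in e$,
\begin{equation}\label{eq:rel}
\|y_vy_w\|_2\to0,\qquad\rho(y_vy_w)\to0,\qquad\Big\|y-\sum_{v\in e}y_v\Big\|_2\to0.
\end{equation}
It follows that $\lim\|y\|_2^2\ge\delta$ and that $\|[y,y_v]\|_2\to0$ for all $v\in\Vc$.

For $0<t<\delta/(2|\Vc|)$ let $q_t=1_{[t,1]}(y)$. Since $\|y\|_2^2\le\rho(q_t)+t\rho(y)$, we have
\[
\delta/2\le\lim\rho(q_t)\le|\Vc|/t.
\]
Choose a point $t$ at which the monotone function $t\mapsto\lim\rho(q_t)$ is continuous, and put $q=q_t$. Then $\lim\|q-f(y)\|_2$ can be made arbitrarily small with a Lipschitz function $f$. The inequality $\|[f(y),y_v]\|_2\le\operatorname{Lip}(f)\|[y,y_v]\|_2$ therefore shows that $\|[q,y_v]\|_2\to0$.

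Form the tracial ultraproduct of the matrix algebras obtained by compressing to $q$. The sequences $qy_vq$ and $qyq$ define positive elements $Y_v$ and $Y\ge t1$ in it. As $\rho(q)$ is bounded below, \eqref{eq:rel} gives $Y_vY_w=0$ for distinct $v,w\in e$, and $\sum_{v\in e}Y_v=Y$. So the support projections of the $Y_v$ form a solution of $H$. This is a contradiction.
\end{proof}

We now pass to tensor powers. Let $\Xc$ be the vector space spanned by symbols $p_v$, for $v\in\Vc$, subject to the relations that $\sum_{v\in e}p_v$ does not depend on $e$. For $N\ge1$, let
\[
J=\bigsqcup_{k=1}^N\Vc^k,\qquad\Omega=\{1,\ldots,N\}\times\Ec^N\times\big(\{\pm1\}^{\Vc}\big)^N,
\]
and give $\Omega$ the uniform measure. For $\omega=(k,(e_j),(\sigma_j))\in\Omega$, put
\[
s_j=\sum_{v\in e_j}\sigma_j(v)p_v\in\Xc.
\]
For $\alpha\in J$, define $x_\alpha\in\Cpx^\Omega\otimes\Xc^{\otimes N}$ by
\begin{equation}\label{eq:xalpha}
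x_\alpha(\omega)=p_{v_1}\otimes\cdots\otimes p_{v_k}\otimes s_{k+1}\otimes\cdots\otimes s_N
\end{equation}
if $\alpha=(v_1,\ldots,v_k)\in e_1\times\cdots\times e_k$, and by $x_\alpha(\omega)=0$ otherwise.

\begin{prop}\label{prop:key}
Let $H$ be obstructed and let $\delta>0$. The following holds for all sufficiently large $N$. If $T:\Xc^{\otimes N}\to M_d(\Cpx)$ is linear, with $d$ arbitrary, and the elements $a_\alpha=(\id\otimes T)(x_\alpha)$ of $\Cpx^\Omega\otimes M_d(\Cpx)$ satisfy $\sum\|a_\alpha\|_2^2\le1$, then
\[
\sum_{\alpha\in J}\|\kappa(a_\alpha)\|_2^2\le\delta.
\]
\end{prop}
\begin{proof}
For a function $f\ge0$ on $[0,\infty)$ with $f(0)=0$, and for $0\le k\le N$, put
\[
\Sigma_k(f)=\Ex\sum_{v_1\in e_1,\ldots,v_k\in e_k}\tr f\Big(\big|T(p_{v_1}\otimes\cdots\otimes p_{v_k}\otimes s_{k+1}\otimes\cdots\otimes s_N)\big|^2\Big),
\]
where the expectation is over all the $e_j$ and $\sigma_j$. Then
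\begin{equation}\label{eq:avg}
\sum_\alpha\tr f(|a_\alpha|^2)=\frac1N\sum_{k=1}^N\Sigma_k(f).
\end{equation}
We use the three functions
\[
f_0(y)=y,\qquad f_1(y)=\log(1+y),\qquad f_2(y)=y^2/(1+y)^2.
\]
Orthogonality of the signs shows that $\Sigma_k(f_0)$ does not depend on $k$, so it is at most $1$ by~\eqref{eq:avg}. Hence $\Sigma_k(f_1)$ and $\Sigma_k(f_2)$ lie in $[0,1]$.

Fix $k\ge1$. For $v\in\Vc$, let $b_v$ be the block--diagonal matrix with blocks
\[
T(p_{v_1}\otimes\cdots\otimes p_{v_{k-1}}\otimes p_v\otimes s_{k+1}\otimes\cdots\otimes s_N).
\]
The blocks are indexed by all choices of $(e_j,\sigma_j)_{j\ne k}$ and of $v_j\in e_j$ for $j<k$. Let $\rho$ be the trace that sums $\tr$ over the $v_j$ and averages over the other indices. All blocks have the same weight, so $\rho$ is a multiple of the usual trace. By linearity of $T$, the sum $\sum_{v\in e}b_v$ does not depend on $e$. Furthermore,
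\[
\Sigma_k(f)=\avg_e\sum_{v\in e}\rho\big(f(|b_v|^2)\big),\qquad
\Sigma_k(f_1)-\Sigma_{k-1}(f_1)=\avg_e\Delta_e\ge0.
\]

Let $\eta$ be given by Lemma~\ref{lem:rigid} for $\delta/2$. The increments of $\Sigma_k(f_1)$ are nonnegative and have sum at most $1$, so at most $1/\eta$ of them exceed $\eta$. For every other $k$, the lemma gives $\Sigma_k(f_2)\le\delta/2$. By~\eqref{eq:avg},
\[
\sum_\alpha\|\kappa(a_\alpha)\|_2^2\le\frac\delta2+\frac1{\eta N}\,,
\]
which is at most $\delta$ for large $N$.
\end{proof}

\section{The gap between $\Fc_n$ and $\Gc_n$}\label{sec:gap}

Keep the notation of the previous section, and let $(z_\alpha)_{\alpha\in J}$ be the commuting family or a free family. The algebras $C^*(z_\alpha:\alpha\in J)$ and $\Cpx^\Omega$ are represented by matrices, so their tensor product lies in some $M_n(\Cpx)$. Let $\Bc$ be the diagonal algebra $\Cpx^n$ in the commuting case, and $M_n(\Cpx)$ in the free case. Put
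\[
w=\sum_{\alpha\in J}z_\alpha\otimes x_\alpha\in\Bc\otimes\Xc^{\otimes N}.
\]
Let $\Pi$ be the orthogonal projection of $L^2(\Bc,\tr)$ onto the subspace
\[
\big\{(\id\otimes\ell)(w)\mid\ell\text{ is a linear functional on }\Xc^{\otimes N}\big\}.
\]
We also write $\Pi$ for $\Pi\otimes\id$. In the commuting case, $\Pi$ is an $n\times n$ matrix with entries in $\Rat(i)$, and it can be computed from $H$ and $N$.

\begin{prop}\label{prop:test}
\begin{enumerate}[(i)]
\item If $H$ has a solution in $\Mcal$, then there is a unitary $U\in\Bc\otimes\Mcal^{\otimes N}$ with $\Pi U=U$.
\item Let $H$ be obstructed and let $\eps>0$. If $N$ is large enough (and then, in the free case, the order is large enough), every contraction $V\in\Bc\otimes M_d(\Cpx)$, for every $d$, satisfies $\|\Pi V\|_2\le\gamma+\eps$.
\item In the commuting case of (ii), we may also require that every contraction $V$ with $\Pi V=V$ satisfies $\|V\|_2^2\le\frac12+\eps$.
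\end{enumerate}
\end{prop}
\begin{proof}
A solution defines a linear map $\Xc\to\Mcal$ by $p_v\mapsto P_v$. Let $U$ be the image of $w$ under its $N$th tensor power. Clearly $\Pi U=U$. For each $\omega$, the first $k$ factors in~\eqref{eq:xalpha} become a partition of unity indexed by $\alpha$, and the remaining factors become a fixed symmetry. So $U$ is unitary. This proves (i).

For (ii), consider the $d^2$ matrix entries of $\Pi V$. Each lies in the range of $\Pi$, so there is a linear map $T:\Xc^{\otimes N}\to M_d(\Cpx)$ with
\begin{equation}\label{eq:PiV}
\Pi V=(\id\otimes T)(w)=\sum z_\alpha\otimes a_\alpha.
\end{equation}
Put $\beta=\|\Pi V\|_2^2=\sum\|a_\alpha\|_2^2$, and assume $\beta>0$. Take $\delta$ from Lemma~\ref{lem:lind}, and then $N$ from Proposition~\ref{prop:key}. Applying both results to $T/\sqrt\beta$, we get
\[
\beta=\tr(V^*\,\Pi V)\le\|\Pi V\|_1\le(\gamma+\eps)\sqrt\beta.
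\]
This proves (ii).

In (iii), the $a_\alpha$ in~\eqref{eq:PiV} are Fourier coefficients of the contraction $V$. They are therefore contractions, and $\|a_\alpha\|_4^4\le4\|\kappa(a_\alpha)\|_2^2$. Since $\beta\le1$, Proposition~\ref{prop:key} applies to $T$. Expanding the fourth moment gives
\[
\beta\ge\|V\|_4^4=\Big\|\sum a_\alpha^*a_\alpha\Big\|_2^2+\Big\|\sum a_\alpha a_\alpha^*\Big\|_2^2-\sum\|a_\alpha\|_4^4\ge2\beta^2-4\delta.
\]
Hence $\beta\le\frac12+4\delta$, and we may take $\delta\le\eps/4$.
\end{proof}

For the rest of this section we use the commuting family. For unitaries $V=(V_1,\ldots,V_n)$ we have
\begin{equation}\label{eq:val}
\sum_{j,k}\Pi_{jk}\,\tau(V_j^*V_k)=n\|\Pi V\|_2^2.
\end{equation}
We also need test matrices with zero diagonal. For integers $\Lambda,m\ge2$, let $J_m$ be the $m\times m$ matrix of ones, and put
\[
A(N,\Lambda,m)=\frac1{nm(m-1)}\big(I_n-\Lambda(I_n-\Pi)\big)\otimes(J_m-I_m).
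\]

\begin{lemma}\label{lem:zero}
If $H$ has a tracial solution, then $v_\Gc(A(N,\Lambda,m))\ge1$, and if it has a matrix solution, then $v_\Fc(A(N,\Lambda,m))\ge1$. If $H$ is obstructed and $\eps>0$, then $v_\Fc(A(N,\Lambda,m))\le\frac12+3\eps$ for some $N,\Lambda,m$.
\end{lemma}
\begin{proof}
Put $Q(V)=\|V\|_2^2-\Lambda\|V-\Pi V\|_2^2$. Consider $m$ tuples $V^{(1)},\ldots,V^{(m)}$, each of $n$ unitaries, and let $B$ be their average. The value of $A(N,\Lambda,m)$ on their joint moment matrix is
\begin{equation}\label{eq:Q}
\frac{m^2Q(B)-\sum_lQ(V^{(l)})}{m(m-1)}\le\frac{mQ(B)+\Lambda}{m-1}\,.
\end{equation}
If every $V^{(l)}$ is the tuple $U$ of Proposition~\ref{prop:test}(i), the left--hand side is $1$. This proves the first statement.

Now let $H$ be obstructed, and fix $N$ as in Proposition~\ref{prop:test}(iii). Let $B$ be a tuple of $d\times d$ contractions with $Q(B)\ge0$. Then $D=B-\Pi B$ satisfies $\|D\|_2^2\le1/\Lambda$. For $\eta>0$, let $r\in M_d(\Cpx)$ be the spectral projection of $\sum_jD_j^*D_j$ for $[0,\eta^2]$. Then $\tr(1-r)\le n/(\Lambda\eta^2)$ and $\|D_jr\|\le\eta$. So $(\Pi B)r/(1+\eta)$ is a tuple of contractions fixed by $\Pi$, and
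\[
\|B\|_2\le(1+\eta)\big(\tfrac12+\eps\big)^{1/2}+\eta+\Big(\frac n{\Lambda\eta^2}\Big)^{1/2}.
\]
Taking $\eta$ small and then $\Lambda$ large, we get $Q(B)\le\frac12+2\eps$ for all tuples $B$ of matrix contractions. Finally, take $m$ large in~\eqref{eq:Q}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $H$ as in Theorem~\ref{thm:MIP}(ii).

The inequality in (ii) follows from Proposition~\ref{prop:round}(ii), since $\sum A_{jk}Z_{jk}\ge0$ when $A$ and $Z$ are positive semidefinite. For the example take $A=\Pi$. We have $v_\Theta(\Pi)\le n$, because $\Pi\le I$ and every element of $\Theta_n$ has trace $n$. By~\eqref{eq:val} and Proposition~\ref{prop:test}, we have $v_\Gc(\Pi)=n$ and $v_\Fc(\Pi)\le(\sqrt\pi/2+\eps)^2n$. As $\eps$ is arbitrary, this proves (ii).

Proposition~\ref{prop:round}(i) gives the inequality in (iii), as well as $a_X\ge1/2$ for all $X\in\Theta_n$. Lemma~\ref{lem:zero} gives the example $A$. Choose a tracial moment matrix $X$ with $\sum A_{jk}X_{jk}\ge1$. Since $A$ has zero diagonal, its value on $tX+(1-t)I$ is at least $t$. Hence $a_X\le v_\Fc(A)$, which proves (iii).

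For (i), recall that every element of $\Theta_n$ has Schur multiplier norm $1$. By Proposition~\ref{prop:round}(ii), every $X\in\Theta_n$ is within distance
\[
(1-\tfrac\pi4)\|X-Z\|_S\le2-\tfrac\pi2
\]
of $\Fc_n$. For the reverse bound, take $A$ as in (ii) and $X\in\Gc_n$ with $\sum A_{jk}X_{jk}=n$, and let $Y\in\Fc_n$. A Schur multiplier has the same norm on the trace class as on $M_n(\Cpx)$. Apply $X-Y$ to $J_n/n$, and note that $X-Y$ has trace zero and $A^t$ is a projection. With $\Tr$ the unnormalized trace, this gives
\[
\|X-Y\|_S\ge\frac1n\Tr|X-Y|\ge\frac2n\Tr\big(A^t(X-Y)\big)\ge2-\frac\pi2-2\eps.
\]
Adjoining further unitaries does not decrease the distance to $\Fc_n$, since passing to a corner does not increase $\|\cdot\|_S$. So the limit exists and equals $2-\pi/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:undec}]
Suppose such an algorithm exists. Given a Turing machine, compute $H$ as in Theorem~\ref{thm:MIP}(i). Run the algorithm on the matrices $\Pi/n$ for $N=1,2,\ldots$ in the positive case, or on an enumeration of the matrices $A(N,\Lambda,m)$ in the case of zero diagonal.

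If the machine halts, then all these matrices have $v_\Fc\ge1$, so every output satisfies $\beta\ge1$. If it does not halt, then by Proposition~\ref{prop:test} or Lemma~\ref{lem:zero} one of them has $v_\Fc<c$, and the corresponding output satisfies $\beta<1$. Running this search in parallel with the machine decides the halting problem.
\end{proof}

\begin{remark}
Complex coefficients are essential. By~\cite[Theorem~3.1]{DJ}, every real correlation matrix lies in $\Fc_n$, so $v_\Fc(A)=v_\Theta(A)$ when $A$ is real. The Clifford matrices used there also show that Proposition~\ref{prop:gauss} fails for real Gaussian variables.
\end{remark}

\section{Factorizable channels}\label{sec:channels}

In this section $\gamma=8/(3\pi)$. We begin with the analogue of Proposition~\ref{prop:round}(ii).

\begin{lemma}\label{lem:freeround}
For every unital, trace--preserving, completely positive map $\Phi$ on $M_n(\Cpx)$, there is $\Psi\in\FM_n^{\rm mat}$ such that $\Psi-\gamma^2\Phi$ is completely positive.
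\end{lemma}
\begin{proof}
Write $\Phi(b)=\sum K_j^*bK_j$, where $\sum K_j^*K_j=\sum K_jK_j^*=1$. Let $g_j$ be free standard circular elements. Put $x=\sum K_j\otimes g_j$ and $E=\id\otimes\tau$. In the expansion of moments over noncrossing pairings, each innermost pair of factors $x,x^*$ contributes $\sum K_j^*K_j$ or $\sum K_jK_j^*$, that is, $1$. Consequently $x^*x$ has the same distribution as $g^*g$, and for every polynomial $f$,
\[
E\big((1\otimes g_j^*)\,xf(x^*x)\big)=\tau\big(g^*gf(g^*g)\big)K_j.
\]
This distribution has no atom at zero, so the polar part $U$ of $x$ is unitary. Approximating $U$ in $L^2$ by elements $xf(x^*x)$ gives
\[
E\big((1\otimes g_j^*)U\big)=\tau(|g|)K_j=\gamma K_j.
\]
Thus $r=U-\gamma x$ satisfies $E((1\otimes g_j^*)r)=0$ for all $j$, and
\[
\Phi_U(b)=\gamma^2\Phi(b)+E\big(r^*(b\otimes1)r\big).
\]
The von Neumann algebra generated by the $g_j$ embeds in a matrix ultraproduct, by Voiculescu's asymptotic freeness theorem. Lifting $U$ to unitary matrices shows that $\Psi=\Phi_U$ lies in $\FM_n^{\rm mat}$.
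\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:channels}]
In Lemma~\ref{lem:freeround} we have $\Psi=\gamma^2\Phi+(1-\gamma^2)\Phi'$ with $\Phi'$ unital and completely positive. So
\[
\|\Phi-\Psi\|_{cb}\le2(1-\gamma^2)=2-\frac{128}{9\pi^2}\,.
\]

For the reverse bound, write a unitary $V\in M_n(\Cpx)\otimes\Mcal$ as $\sum K_j\otimes\xi_j$, with the $\xi_j$ orthonormal in $L^2(\Mcal)$. Then $\Phi_V(b)=\sum K_j^*bK_j$. The normalized Choi matrix of the adjoint of $\Phi_V$ is the density operator
\[
D_V=\sum_j\langle\,\cdot\,,K_j\rangle K_j
\]
on $L^2(M_n(\Cpx),\tr)$, and $\Tr(\Pi D_V)=\|\Pi V\|_2^2$.

Take $H$ as in Theorem~\ref{thm:MIP}(ii), and take $\Pi$ and $U$ from Proposition~\ref{prop:test} for a free family. For every unitary $V\in M_n(\Cpx)\otimes M_d(\Cpx)$, we get
\[
\|\Phi_U-\Phi_V\|_{cb}\ge\Tr|D_U-D_V|\ge2\Tr\big(\Pi(D_U-D_V)\big)\ge2\big(1-(\gamma+\eps)^2\big).
\]
This bound passes to the closure $\FM_n^{\rm mat}$, and $\eps$ is arbitrary.
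\end{proof}

\begin{remark}
The proof of Lemma~\ref{lem:rigid} is by compactness, and we have not estimated the size $n$ needed to come within $\eps$ of the limiting constants. We also do not know the least $n$ for which $\Fc_n\ne\Gc_n$.
\end{remark}

\end{document}
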